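\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\JJ}{\mathcal J}
\newcommand{\GG}{\mathsf G}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\AT}{\mathrm{AT}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\title[Log-Sobolev inequality for near-critical $O(n)$ models]{The log-Sobolev inequality for spread-out $O(n)$ models up to the critical point in high dimensions}
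\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the classical $O(n)$ spin model on $\Z^d$ with a sufficiently spread-out interaction of finite range, for any $n\ge2$ and $d\ge38$. We show that, throughout the high temperature phase, the optimal constant in the log-Sobolev inequality is comparable to the susceptibility, so that the dynamical critical exponent is $z=2$. At the critical point, the constant of a box of side $N$ is $O(N^2)$, uniformly in boundary conditions and external fields. The main step is to prove that, close to criticality, no external field increases the norm of the covariance matrix. For Ising spins this follows from a correlation inequality of Ding, Song and Sun, which is false for vector spins.
\end{abstract}

\maketitle

\section{Introduction}

We study how slowly the classical $O(n)$ model relaxes to equilibrium near its critical temperature. The spins take values in the sphere $\{\sigma\in\R^n:|\sigma|=\sqrt n\}$, $n\ge2$, with uniform probability measure $d\sigma$. The cases $n=2$ and $n=3$ are the XY and Heisenberg models. Fix a nonzero function $\phi\in C_c^\infty(\R^d)$ which is nonnegative, positive definite, and invariant under signed permutations of the coordinates. The spread-out interaction of range $R\geq1$ is
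\[
J(x,y)=\frac{\phi((x-y)/R)}{\sum_{z\in\Z^d}\phi(z/R)},\qquad x,y\in\Z^d .
\]
On the torus $\Lambda_L=(\Z/L\Z)^d$ we use its periodisation. If $V$ is a torus or a finite subset of $\Z^d$, and $h\in(\R^n)^V$, the Gibbs measure is
\begin{equation}\label{gibbs}
d\mu^V_{\beta,h}\propto\exp\Big(\frac\beta2\sum_{x,y\in V}J(x,y)\,\sigma_x\cdot\sigma_y+\sum_{x\in V}h_x\cdot\sigma_x\Big)\prod_{x\in V}d\sigma_x .
\end{equation}
Any boundary condition can be absorbed into $h$. We write $\mu^L_{\beta,h}$ when $V=\Lambda_L$, and define the susceptibility and the critical point by
\[
\chi_L(\beta)=\sum_{x\in\Lambda_L}\mu^L_{\beta,0}(\sigma_0^1\sigma_x^1),\qquad
\chi(\beta)=\limsup_{L\to\infty}\chi_L(\beta),\qquad
\beta_c=\sup\Big\{\beta:\sup_{\beta'\le\beta}\chi(\beta')<\infty\Big\}.
\]

Let $\Ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$, and let $\Ent_x$ be the entropy for the conditional law of $\sigma_x$ given the other spins. We denote by $\LS(\mu)$ and $\AT(\mu)$ the smallest constants such that
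\begin{equation}\label{LSI}
\Ent_\mu(f^2)\le\LS(\mu)\sum_x\mu\big(|\nabla_{\sigma_x}f|^2\big),\qquad
\Ent_\mu(f)\le\AT(\mu)\sum_x\mu\big(\Ent_xf\big)
\end{equation}
for all smooth $f>0$. The first is the logarithmic Sobolev inequality (LSI), and the second is approximate tensorisation of entropy. They bound the time scale of entropy decay, and hence the relaxation time, of the Langevin and heat-bath dynamics respectively. The theory of dynamic critical phenomena \cite{HH} predicts that, for $d>4$ and every $n$, these times grow like the square of the correlation length, that is, like $\chi(\beta)\asymp(\beta_c-\beta)^{-1}$.

An LSI uniform in the volume follows from strong spatial mixing \cite{SZ}, and explicit high temperature conditions for the $O(n)$ model are given in \cite{BB1,LeLi}. Results near the critical point are much scarcer. For the planar Ising model, polynomial mixing at criticality is due to Lubetzky and Sly \cite{LuSl}. Bauerschmidt and Bodineau \cite{BB2} determined the spectral gap of the four-dimensional \emph{hierarchical} $n$-component $|\varphi|^4$ model. The closest work to ours is that of Bauerschmidt and Dagallier \cite{BD}, who proved a bound polynomial in $(\beta_c-\beta)^{-1}$ for the Ising model in $d\ge5$. We know of no polynomial bound near $\beta_c$ for vector spins on $\Z^d$. Our first result gives the predicted order in high dimensions.

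\begin{theorem}\label{thm:LS}
Let $d\ge38$ and $n\ge2$. There are constants $R_0$ and $C$, depending only on $d$, $n$ and $\phi$, such that the following holds for $R\ge R_0$.

\noindent{\rm(i)} For every $\beta<\beta_c$ and all sufficiently large $L$,
\[
\chi_L(\beta)\le\LS(\mu^L_{\beta,0})\le\sup_h\LS(\mu^L_{\beta,h})\le C\chi_L(\beta).
\]

\noindent{\rm(ii)} If $V\subset\Z^d$ lies in a cube of side $N$, then for every $\beta\le\beta_c$ and every $h$,
\[
\LS(\mu^V_{\beta,h})\le C\min\Big\{\frac1{\beta_c-\beta},\ \Big(1+\frac NR\Big)^2\Big\}.
\]

\noindent The same bounds hold with $\AT$ in place of $\LS$.
\end{theorem}

The multiscale Bakry--\'Emery criterion \cite{BB3,BBD} and stochastic localisation \cite{CE} both reduce such a statement to a bound on the covariance matrix of the spins which is \emph{uniform in the external field}. In \cite{BD} this bound comes from the inequality of Ding, Song and Sun \cite{DSS}: truncated Ising correlations are largest at zero field. For vector spins that inequality is false. Take two XY spins with coupling $K$ and opposite fields $\pm He_1$, where $1\ll\sqrt K\ll H\ll K$. Both spins align along $e_2$ or both along $-e_2$, so the norm of the covariance matrix is close to $4$, whereas at zero field it is at most $2$. Our second result says that, in the models above, zero field is nevertheless the worst case.

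\begin{theorem}\label{thm:cov}
Under the assumptions of Theorem~\ref{thm:LS}, we have $\beta_c=1+O(R^{-d})$ and
\begin{equation}\label{gamma}
\chi(\beta)=\frac{1+O(R^{-d})}{\beta_c-\beta},\qquad 0\le\beta<\beta_c .
\end{equation}
For $\beta<\beta_c$ and all sufficiently large $L$,
\begin{equation}\label{DSS}
\sup_h\big\|\Cov_{\mu^L_{\beta,h}}(\sigma)\big\|_{\op}\le1.01\,\chi_L(\beta),
\end{equation}
and the supremum is equal to $\chi_L(\beta)$ whenever $\chi_L(\beta)\ge C$. Moreover, the Fourier transform of the zero field two-point function is
\begin{equation}\label{OZ}
\sum_x e^{ip\cdot x}\mu^L_{\beta,0}(\sigma^1_0\sigma^1_x)=\Big(\chi_L(\beta)^{-1}+\big(\beta+O(R^{-d})\big)\big(1-\hat J(p)\big)\Big)^{-1}.
\end{equation}
\end{theorem}

By \eqref{OZ}, the correlation length $\xi$, defined by the width of this Fourier transform, satisfies $\xi^2\asymp R^2\chi$ near $\beta_c$. Theorem~\ref{thm:LS}(i) thus says that $z=2$. Its lower bound is proved with a linear test function, so the relaxation times of both dynamics are of order $\chi_L(\beta)$ too.

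\begin{remark}
The restriction $d\ge38$ comes from crude powers in Lemma~\ref{lem:loop}, and we expect both theorems to hold for $d\ge5$. We do not treat the nearest-neighbour interaction, and we do not prove a lower bound matching (ii) at $\beta_c$. Static critical behaviour has been obtained for related models by the lace expansion when $n\le2$ \cite{BHH}, and by the renormalisation group for all $n$ \cite{BBS}. What is needed here is control in every inhomogeneous field.
\end{remark}

The proof uses no correlation inequality. We write the covariance as $\Pi(1-\beta J\Pi)^{-1}$, and view $\Pi$ as a function of the total local field $b$. To leading order $\Pi$ is the single-spin covariance, which a local field $b_x$ lowers by an amount $M_x\asymp|b_x|^2\wedge1$. We show that the rest of $\Pi$ differs from its zero field value by at most $O(R^{-d})$ times a weighted average of $M$. The local gain then absorbs the nonlocal error, for every profile $b$ and however close $\beta$ is to $\beta_c$. The bound on the error uses the covariance bound itself, and the loop is closed by continuity in $\beta$, as in the lace expansion \cite{Sl}.

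\section{Preliminaries}\label{sec:prelim}

Constants $C,c$, and those implicit in $O(\cdot)$, depend only on $d$, $n$ and $\phi$. We assume that $R$ is large and $L>R$, and we set
\[
\ep=R^{-d}.
\]
For sites, $|x-y|$ is the $\ell^\infty$ distance, on $\Z^d$ or on the torus. Scalar kernels act on $(\R^n)^\Lambda$ componentwise. A convolution kernel is \emph{isotropic} if it is invariant under signed permutations of the coordinates.

A \emph{tensor} of order $k\ge2$ assigns a multilinear form $T(x_1,\dots,x_k)$, with operator norm $|T(x_1,\dots,x_k)|$, to each $k$-tuple of sites. For $\gamma\in[0,1]$ let
\begin{equation}\label{norm}
\|T\|_\gamma=\max_{i}\ \sup_{x_i}\sum_{(x_l)_{l\ne i}}|T(x_1,\dots,x_k)|\Big(1+\frac{\gamma}R\diam\{x_1,\dots,x_k\}\Big)^4 .
\end{equation}
If $T$ is obtained by contracting one index of $T'$ with one index of $T''$, then $\|T\|_\gamma\le\|T'\|_\gamma\|T''\|_\gamma$. The norm increases with $\gamma$, and $\|T\|_1\le\gamma^{-4}\|T\|_\gamma$. For operators, $\|T\|_\op\le\|T\|_0$. We fix $C_1\ge1$ such that
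\begin{equation}\label{Jnorm}
\|J\|_\gamma\le1+C_1\gamma,\qquad\gamma\in[0,1].
\end{equation}

\subsection{A single spin}
Let $\psi(y)=\log\int e^{y\cdot\sigma}d\sigma$ for $y\in\R^n$. This function is even and convex, its derivatives of every positive order are bounded, and $\psi''(0)=1$. The next lemma is a strict form of an inequality of Dyson, Lieb and Simon \cite{DLS}.

\begin{lemma}\label{lem:psi}
There are $c_0\in(0,\frac12]$ and $C_0\ge1$ such that, with $M(y)=c_0(|y|^2\wedge1)$,
\[
0\le\psi''(y)\le1-M(y),\qquad|\psi''(y)-1|\le C_0M(y).
\]
\end{lemma}

\begin{proof}
The product formula for Bessel functions gives $e^{\psi(y)}=\prod_j(1+|y|^2/a_j^2)$ with $a_j>0$, and $\sum_j2a_j^{-2}=1$ because $\psi''(0)=1$. The eigenvalues of $\psi''(y)$ are
\[
\sum_j\frac2{a_j^2+|y|^2}\qquad\text{and}\qquad\sum_j\frac{2(a_j^2-|y|^2)}{(a_j^2+|y|^2)^2}.
\]
The first is the larger, and it is at most $1-2a_1^{-2}+2(a_1^2+|y|^2)^{-1}$. The other bound follows from Taylor's formula, since $\psi'''(0)=0$.
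\end{proof}

The single-spin measures proportional to $e^{y\cdot\sigma}d\sigma$ satisfy an LSI with a constant independent of $y\in\R^n$; see \cite{ZQM,BB1}. Therefore, for all the measures \eqref{gibbs},
\begin{equation}\label{LSAT}
\LS(\mu)\le C\,\AT(\mu).
\end{equation}

\subsection{The random walk with step distribution $J$}
As an operator, $0\le J\le1$. Let $\nabla^j$ denote any product of $j$ forward lattice differences.

\begin{lemma}\label{lem:walk}
On $\Z^d$, for $k\ge1$, $0\le j\le3$ and $\ell=R\sqrt k$,
\begin{equation}\label{heat}
|\nabla^jJ^k(0,x)|\le C\ell^{-d-j}(1+|x|/\ell)^{-d-5}.
\end{equation}
In particular, $J^k(x,y)\le C(\ell^{-d}+L^{-d})$ on $\Lambda_L$.
\end{lemma}

\begin{proof}
By Poisson summation, $\hat J(p)$ is a multiple of $\sum_m\hat\phi(R(p+2\pi m))$. Hence, for $p\in[-\pi,\pi]^d$, every multi-index $\alpha$ and every $s$,
\begin{equation}\label{Jhat}
0\le\hat J(p)\le(1+cR^2|p|^2)^{-1},\quad|\nabla\hat J(p)|\le CR^2|p|,\quad|\partial^\alpha\hat J(p)|\le C_{\alpha,s}R^{|\alpha|}(1+R|p|)^{-s}.
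\end{equation}
We claim that $|\partial^\alpha\hat J^k|\le C_{\alpha,s}\ell^{|\alpha|}(1+\ell|p|)^{-s}$. For bounded $k$ this follows from the last estimate. For large $k$, use the chain rule, together with $k|\partial^{\alpha}\hat J|\le C_\alpha\ell^{|\alpha|}(1+\ell|p|)$ for $\alpha\ne0$, and $\hat J^{k/2}\le C_s(1+\ell|p|)^{-s}$. Fourier inversion and integration by parts give \eqref{heat}. Periodising gives the bound on the torus.
\end{proof}

The following lemma says that an isotropic kernel of total mass zero is no worse than a multiple of $1-J$. Estimates of this kind are familiar from the lace expansion; compare \cite{BHK}.

\begin{lemma}\label{lem:iso}
Let $0\le\gamma\le\kappa\le1$ with $\kappa>0$, and let $G=(1-(1-\kappa)J)^{-1}J$. If $f$ is an isotropic kernel on $\Lambda_L$ with $\sum_xf(x)=0$, then
\[
\|Gf\|_\gamma\le C\sum_x|f(x)|\,(1+|x|/R)^3(1+\gamma|x|/R).
\]
\end{lemma}

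\begin{proof}
Lift $f$ to $\Z^d$ by dividing each value equally among its representatives in $[-L/2,L/2]^d$. Periodisation does not increase the norm, so we may work on $\Z^d$. Summing \eqref{heat} in $G=\sum_{k\ge1}(1-\kappa)^{k-1}J^k$, and using $(1-J)G=J-\kappa JG$, we get
\[
\|G\|_\gamma\le C/\kappa,\qquad\|\nabla^3G\|_\gamma\le CR^{-3},\qquad\|(1-J)G\|_\gamma\le C.
\]
The first bound takes care of the part of $f$ in $\{|x|>R/\kappa\}$, with its total mass subtracted at the origin. So assume that $f$ is supported in $\{|x|\le R/\kappa\}$.

The second moment of $J$ is of order $R^2$. By isotropy there is therefore a number $a$, with $|a|\le CR^{-2}\sum|x|^2|f(x)|$, such that $f'=f-a(J-1)$ annihilates all polynomials of degree at most two. Write $\delta_y-\delta_0$ as a sum of first differences along a shortest path, and iterate this three times. This expresses $f'$ as a combination of differences of $\delta_0$ of order at most two, plus $\sum_\alpha\nabla^3_\alpha f_\alpha$. Here the $f_\alpha$ are supported in $\{|x|\le CR/\kappa\}$, and $\sum|f_\alpha|\le C\sum|f'(x)|(1+|x|)^3$. The first combination annihilates quadratic polynomials, so it vanishes. The weight in \eqref{norm} is bounded on the support of $f_\alpha$, and the claim follows from the other two bounds on $G$.
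\end{proof}

\subsection{Stochastic localisation}
We use the following result of Chen and Eldan \cite{CE}, and recall its proof for completeness.

\begin{lemma}\label{lem:loc}
Let $V$ be finite, and let $(J_t)_{t\in[0,T]}$ be a Lipschitz path of symmetric $V\times V$ matrices with $J_T=0$ and $0\le-\partial_tJ_t\le1$. Let $d\mu_{t,h}\propto\exp(\frac12\jb{\sigma,J_t\sigma}+\jb{h,\sigma})\prod_x d\sigma_x$. If $\|\Cov_{\mu_{t,h}}(\sigma)\|_\op\le\alpha_t$ for all $t$ and $h$, then
\[
\sup_h\AT(\mu_{0,h})\le\exp\Big(\int_0^T\alpha_t\,dt\Big).
\]
\end{lemma}

\begin{proof}
Let $C_t=-\partial_tJ_t$. Solve $dh_t=C_t\mu_t(\sigma)\,dt+C_t^{1/2}dB_t$ with $h_0=h$, where $\mu_t=\mu_{t,h_t}$. By It\^o's formula, $Z_t=\mu_t(f)$ is a martingale with $dZ_t=\jb{\Cov_{\mu_t}(f,\sigma),C_t^{1/2}dB_t}$. Hence
\[
\frac d{dt}\E\Ent_{\mu_t}(f)=-\frac12\,\E\,\frac{|C_t^{1/2}\Cov_{\mu_t}(f,\sigma)|^2}{Z_t}.
\]
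The hypothesis gives $\log\mu_t(e^{\jb{v,\sigma-\mu_t(\sigma)}})\le\alpha_t|v|^2/2$ for all $v$. By the entropy inequality, $|\Cov_{\mu_t}(f,\sigma)|^2\le2\alpha_tZ_t\Ent_{\mu_t}(f)$. Thus $\Ent_{\mu_0}(f)\le e^{\int\alpha}\,\E\Ent_{\mu_T}(f)$. The measure $\mu_T$ is a product, so $\AT(\mu_T)\le1$. Finally, $\E\mu_T=\mu_0$, and $\mu\mapsto\mu(\Ent_xf)$ is concave, being the infimum of $\mu(f\log(f/g)-f+g)$ over $g>0$ not depending on $\sigma_x$.
\end{proof}

\section{Proof of Theorem \ref{thm:LS}}

We deduce Theorem~\ref{thm:LS} from \eqref{gamma} and the next proposition, both of which are proved in Section~\ref{sec:cov}.

\begin{proposition}\label{prop:main}
Let $\beta<\beta_c$ and let $L$ be sufficiently large. Then $\beta+\chi_L(\beta)^{-1}\le2$, and there is a path $(J_t)_{t\in[0,\beta]}$ on $\Lambda_L$ as in Lemma~\ref{lem:loc}, with $J_0=\beta J$, for which $A_t(h)=\Cov_{\mu_{t,h}}(\sigma)$ satisfies the following.

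\noindent{\rm(a)} For all $h$, we have $\|A_t(h)\|_\op\le(t+\chi_L(\beta)^{-1})^{-1}+C$.

\noindent{\rm(b)} If $|h_x|\ge C$ for all $x$ outside a cube of side $N\le L/C$, then $\|A_t(h)\|_\op\le C(1+N/R)^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:LS}]
(i) By (a) and Lemma~\ref{lem:loc}, $\AT(\mu^L_{\beta,h})\le C\chi_L(\beta)$, and \eqref{LSAT} gives the bound on $\LS$. For the lower bounds, linearise \eqref{LSI} around $f=1$ in the direction $\sum_x\sigma_x^1$. Its variance at zero field is $L^d\chi_L(\beta)$. Its gradient at each site has norm at most one, and by Lemma~\ref{lem:psi} its single-site conditional variances are at most one. So $\LS\ge2\chi_L(\beta)$ and $\AT\ge\chi_L(\beta)$.

(ii) Let $\beta<\beta_c$ and embed $V$ in a large torus. The measure on $V$ with coupling $J_t|_{V\times V}$ and an arbitrary field is a limit of marginals of measures $\mu_{t,h}$ on the torus. Indeed, put the field $re_1$ on the complement of $V$, let $r\to\infty$, and subtract on $V$ the field induced by the frozen spins. Thus Lemma~\ref{lem:loc} applies on $V$ with
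\[
\alpha_t=\min\big\{(t+\chi_L(\beta)^{-1})^{-1},\ C(1+N/R)^2\big\}+C .
\]
It gives $\AT(\mu^V_{\beta,h})\le C\min\{\chi_L(\beta),(1+N/R)^2\}$. Now let $L\to\infty$ and use \eqref{gamma} and \eqref{LSAT}. The case $\beta=\beta_c$ follows by letting $\beta\uparrow\beta_c$ in \eqref{LSI}.
\end{proof}

\section{Proof of Theorem \ref{thm:cov}}\label{sec:cov}

In this section $\Lambda=\Lambda_L$ is fixed, and $0\le\beta\le\beta_L$, where
\[
\beta_L=\inf\{\beta\ge0:\chi_L(\beta)\ge(L/R)^2\}.
\]
We use two small constants. The first is $c_1=(1000\,C_1)^{-1}$. The second, $\delta_0\le1/202$, is fixed in Subsection~\ref{sub:end} in terms of $d$, $n$ and $\phi$ only.

\subsection{Conventions}
For $t\in[0,\beta]$ put
\[
\tau_0=\chi_L(\beta)^{-1},\qquad\tau=t+\tau_0,\qquad\gamma_t=c_1\tau .
\]
We shall assume that $\frac12\le\beta+\tau_0\le2$. In particular $\tau\le2$.

\smallskip
\noindent\emph{The path of couplings.} When the remaining mass is $\tau$, we remove a part of the interaction which is smooth on the scale $R\tau^{-1/2}$. Let $k(r)=\lceil\delta_0/r\rceil$ and
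\[
Q(\tau)=\frac{101}{100\,\tau}\int_{\tau/101}^{\tau}J^{k(r)}\,dr,\qquad J_t=\beta J-t\,Q(\tau).
\]
The kernel $Q(\tau)$ is an average of powers of $J$, and $Q(\beta+\tau_0)=J$. So $J_0=\beta J$, $J_\beta=0$, $J_t\ge0$ as an operator, and $J_t$ has total mass $\beta-t$. We have
\[
C_t:=-\partial_tJ_t=\frac{\tau_0}\tau\,Q(\tau)+\frac t\tau\cdot\frac{101\,J^{k(\tau)}-J^{k(\tau/101)}}{100}.
\]
Since $k(\tau)\le k(\tau/101)\le101\,k(\tau)$, and $101y-y^s$ increases from $0$ to $100$ on $[0,1]$ when $1\le s\le101$, we get $0\le C_t\le1$.

Every power $J^k$ occurring here has $\delta_0/\tau\le k\le1+101\delta_0/\tau$. So $\|J^k\|_{\gamma_t}\le e^{3C_1c_1}\le1.005$ by \eqref{Jnorm}. Using Lemma~\ref{lem:walk} and $(R/L)^2\le\tau$, we obtain
\begin{equation}\label{Ct}
\|C_t\|_{\gamma_t}\le1.026,\qquad\max_{x,y}|C_t(x,y)|\le C\ep\,\tau^{d/2}.
\end{equation}
From $J-J^k=(1-J)(J+\dots+J^{k-1})$ we also have
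\begin{equation}\label{Yt}
J_t=(\beta-t)J+(1-J)Y_t,\qquad\|Y_t\|_{\gamma_t}\le102\,\delta_0 .
\end{equation}

\smallskip
\noindent\emph{The class of single-site potentials.} Let $\U$ consist of the functions
\[
u(y)=\int\psi(y+a)\,\nu(da),\qquad\text{and set}\qquad M(u)=\int M(a)\,\nu(da),
\]
where $\nu$ is a finitely supported probability measure on $\R^n$, regarded as part of the data. The class $\U$ is convex and closed under shifts. We introduce it because it joins $\psi$ to $\psi(\cdot+a)$ by a segment of bounded length, however large $a$ is.

An \emph{insertion} is a family $g=(g_x)_{x\in\Lambda}$ of smooth functions on $(\R^n)^\Lambda$ whose derivatives of positive order are bounded, and which satisfies $\sup_h\|\partial_h^ig\|_1\le1$ for $1\le i\le5$. Here $\partial^i_hg$ is a tensor of order $i+1$, the extra index being $x$. For $u\in\U^\Lambda$, an insertion $g$, and $\theta\in\R^\Lambda$, define
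\[
F_t(h,\theta)=\log\E\exp\Big(\sum_xu_x(h_x+\eta_x)+\sum_x\theta_xg_x(h+\eta)\Big),
\]
where $\eta$ is centred Gaussian with covariance $J_t$. From now on $\nabla=\partial_h$. Unless stated otherwise, all quantities are evaluated at $\theta=0$ after differentiation. The heat equation gives
\begin{equation}\label{flow}
-\partial_tF_t=\tfrac12\Tr(C_t\nabla^2F_t)+\tfrac12\jb{\nabla F_t,C_t\nabla F_t}.
\end{equation}
The exponent is Lipschitz in $\eta$, so the tilted law of $\eta$ has moments bounded uniformly in $h$. Hence, for fixed $\Lambda$, every derivative of $F_t$ involving at least one $\nabla$ is bounded. The function $F_t(\cdot,0)$ is convex. We put
\[
A_t=\nabla^2F_t,\qquad\Pi_t=A_t(1+J_tA_t)^{-1},\qquad\text{so that}\qquad(1+J_tA_t)^{-1}=1-J_t\Pi_t .
\]
The inverse exists because $J_t\geq0$ and $A_t\ge0$. When $u_x=\psi$ for all $x$, the matrix $A_t$ is the covariance in Proposition~\ref{prop:main}.

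\smallskip
\noindent\emph{The bootstrap hypothesis.} We say that $\beta$ satisfies (H) if
\begin{equation}\tag{H}
\tfrac12\le\beta+\tau_0\le2,\qquad\sup_{t,u,h}\tau\|A_t\|_{\gamma_t}\le1.02,\qquad\sup_{t,u,h}\|\Pi_t\|_{\gamma_t}\le2 .
\end{equation}
We assume (H) throughout the next two subsections. We write $T=O(\tau^{-e})$ if $\|T\|_{\gamma_t}\le C\tau^{-e}$ for all $t$, $u$, $g$ and $h$.

\subsection{Bounds on higher derivatives}
The first step is a tree estimate in the spirit of Brydges and Kennedy \cite{BK}.

\begin{lemma}\label{lem:tree}
For $i\ge1$, $0\le j\le2$ and $2\le i+j\le6$,
\[
\partial_h^i\partial_\theta^jF_t=O(\tau^{-e(i,j)}),\qquad e(i,j)=2.2\,(i+j-2)+1+0.05\,j .
\]
\end{lemma}

\begin{proof}
The case $(i,j)=(2,0)$ is part of (H). Otherwise let $T_t=\partial^IF_t$, where the list $I$ consists of $i$ derivatives in $h$ and $j$ in $\theta$. By \eqref{flow},
\[
-\partial_tT_t=\tfrac12\Tr(C_t\nabla^2T_t)+\jb{\nabla F_t,C_t\nabla T_t}+S_t,\qquad
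S_t=\frac12\sum_{\emptyset\ne I'\subsetneq I}\jb{\nabla\partial^{I'}F_t,\,C_t\nabla\partial^{I\setminus I'}F_t}.
\]
Apply It\^o's formula along $dh_s=C_s\nabla F_s(h_s)\,ds+C_s^{1/2}dB_s$, started from $h$ at time $t$. This gives $T_t(h)=\E T_\beta(h_\beta)+\int_t^\beta\E S_s(h_s)\,ds$. Let $m(t)=\sup_h\|T_t\|_{\gamma_t}$. Since $J_\beta=0$, we have $m(\beta)\le C$. Since $\gamma_t$ is increasing,
\[
m(t)\le C+\int_t^\beta\sup_h\|S_s\|_{\gamma_s}\,ds .
\]

There are $i$ unordered splittings of $I$ in which one part is a single $h$-derivative. By (H) and \eqref{Ct}, each contributes at most $1.05\,m(t)/\tau$ to $\|S_t\|_{\gamma_t}$. For $(i,j)=(1,1)$ there is no other term, and Gronwall's inequality gives the exponent $1.05=e(1,1)$.

For $i+j\ge3$ we use induction on $i+j$, and then on $j$. Every other term of $S_t$ contracts two tensors already estimated, of types $(i_1,j_1)$ and $(i_2,j_2)$ with $i_1+i_2=i+2$ and $j_1+j_2=j$. Their exponents add up to $e(i,j)+1$. Therefore
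\[
m(t)\le C+\int_t^\beta\Big(\frac{1.05\,i}{s+\tau_0}\,m(s)+C(s+\tau_0)^{-e(i,j)-1}\Big)ds .
\]
As $e(i,j)>1.05\,(i+j)$ for $i+j\ge3$, Gronwall's inequality completes the proof.
\end{proof}

\subsection{Recentring at the local field}
We now parametrise the tilt by the total local field
\begin{equation}\label{b}
b=h+J_t\nabla F_t(h,\theta).
\end{equation}
At $\theta=0$, the map $h\mapsto b$ is a local diffeomorphism at bounded distance from the identity, hence a global one. By the implicit function theorem, $h=h_t(b,\theta)$ is smooth for $\theta$ near $0$. We regard $A_t$ and $\Pi_t$ as functions of $(b,\theta)$.

This is a form of the Legendre transform, and the next identity is the corresponding form of Wetterich's flow equation \cite{We}. A related parametrisation of the tilt by a prescribed profile is used in \cite{LLT} to show that the criterion of \cite{BB3} fails for a focusing model.

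\begin{lemma}\label{lem:flow}
Let $\LL_t(b,\theta)=\frac12\Tr(C_tA_t(b,\theta))$. Then, for $\theta$ near $0$,
\[
\Pi_t(b,\theta)=\nabla^2F_\beta(b,\theta)+\Sigma_t(b,\theta),\qquad\text{where}\quad\Sigma_t=\int_t^\beta\partial_b^2\LL_s\,ds .
\]
\end{lemma}

\begin{proof}
Let $m=\nabla F_t(h_t(b,\theta),\theta)$. Then $\partial_bh=(1+J_tA_t)^{-1}$ and $\partial_bm=\Pi_t$. Denote by a dot the derivative in $t$ at fixed $b$. By \eqref{b}, $\dot h=C_tm-J_t\dot m$. By \eqref{flow},
\[
\dot m=-\tfrac12\nabla\Tr(C_tA_t)-A_tC_tm+A_t\dot h=-\tfrac12\nabla\Tr(C_tA_t)-A_tJ_t\dot m .
\]
Since $\partial_b=(1+A_tJ_t)^{-1}\nabla$, this says that $\dot m=-\partial_b\LL_t$. Differentiate in $b$ and integrate from $t$ to $\beta$, where $b=h$.
\end{proof}

The term $\jb{\nabla F_t,C_t\nabla F_t}$ has disappeared. What remains contains a trace against $C_t$, whose entries are very small in high dimensions.

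\begin{lemma}\label{lem:loop}
For $j=0,1,2$ we have $\|\partial_b^2\partial_\theta^j\LL_t\|_{\gamma_t}\le C\ep\,\tau^4$. Consequently
\begin{equation}\label{Sigma}
\|\partial_\theta^j\Sigma_t\|_1\le C\ep,\qquad\|\Sigma_t-\Sigma_0\|_0\le C\ep\,t\,\tau^4 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X(b,\theta)=(h_t(b,\theta),\theta)$. Let $I$ be a list of $k\le4$ derivatives in $(b,\theta)$, of which $j\le2$ are in $\theta$. We claim that
\begin{equation}\label{dX}
\partial^IX=O\big(\tau^{-3.2(k-1)-1.05j}\big).
\end{equation}
By (H), $B:=\partial_bh=1-J_t\Pi_t=O(1)$. Also $\partial_\theta h=-BJ_t\,\partial_\theta\nabla F_t=O(\tau^{-1.05})$. This is the case $k=1$. For $k\ge2$, differentiating \eqref{b} gives
\[
\partial^Ih=-BJ_t\sum D^r\nabla F_t\big[\partial^{I_1}X,\dots,\partial^{I_r}X\big],
\]
where the sum runs over partitions of $I$ into $r\ge2$ blocks and $D=\partial_{(h,\theta)}$. Split each $\partial^{I_l}X$ into its $h$- and $\theta$-components. The $\theta$-component is the identity if $I_l$ is a single $\theta$-derivative, and zero otherwise. By Lemma~\ref{lem:tree} and induction, a term with $j'$ $\theta$-components has exponent at most
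\[
2.2(r-1)+1+0.05j'+3.2(k-r)+1.05(j-j')\le3.2(k-1)+1.05j .
\]
This proves \eqref{dX}.

In the same way, $\partial^IA_t$ is the sum of $D^r\nabla^2F_t[\partial^{I_1}X,\dots,\partial^{I_r}X]$ over partitions into $r\ge1$ blocks. Each term has exponent at most
\[
2.2r+1+3.2(k-r)+1.05j\le3.2k+1.05j\le15 .
\]
To take the trace, bound $C_t$ by its largest entry and sum over the two indices of $A_t$. By \eqref{Ct}, $\|\partial^2_b\partial_\theta^j\LL_t\|_{\gamma_t}\le C\ep\,\tau^{d/2-15}\le C\ep\,\tau^4$, because $d\ge38$. Finally, \eqref{Sigma} follows by integration, using $\|\cdot\|_1\le\gamma_s^{-4}\|\cdot\|_{\gamma_s}$ for the first bound.
\end{proof}

Replacing $u_x$ by $u_x(\cdot+b_x)\in\U$ and $h$ by $h-b$ does not change $A_t$ or $\Pi_t$, and makes the local field zero. So it suffices to study $b=0$, and we write $\Pi_t(u)$ and $\Sigma_t(u)$ for the values there.

By symmetry, $\Pi_t(\psi)=1+\Sigma_t(\psi)$ is a scalar isotropic convolution kernel, and it corresponds to $h=0$. Let $\pi_t$ be its total mass, and let $\tau^*_t=\pi_t^{-1}-(\beta-t)$. The susceptibility of $A_t=\Pi_t(1-J_t\Pi_t)^{-1}$ at zero field is $1/\tau_t^*$, so $\tau_0^*=\tau_0$. By \eqref{Sigma},
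\begin{equation}\label{pi}
\pi_t=1+O(\ep),\qquad\beta+\tau_0=\pi_0^{-1},\qquad\tau^*_t=\tau+O(\ep\,\tau^5).
\end{equation}

\begin{proposition}\label{prop:structure}
Let $u\in\U^\Lambda$ and $M_x=M(u_x)$. Then
\[
\Pi_t(u)=\pi_t+\diag\big(u_x''(0)-1\big)+E+K .
\]
Here $E$ is an isotropic kernel of total mass zero with $\|E\|_1\le C\ep$, and
\[
|K(x,y)|\le\sum_z\Theta(x,y,z)M_z\qquad\text{for some $\Theta\ge0$ with }\|\Theta\|_1\le C\ep .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:flow} we may take $E=\Pi_t(\psi)-\pi_t$ and $K=\Sigma_t(u)-\Sigma_t(\psi)$. The bound on $E$ is contained in \eqref{Sigma}.

Let $f_x=u_x-\psi$. Its derivatives of orders $1$ to $5$ are bounded by $C\int(|a|\wedge1)\,\nu_x(da)\le C\sqrt{M_x}$. The even part of $f_x$ is
\[
\int\Big(\tfrac12\psi(y+a)+\tfrac12\psi(y-a)-\psi(y)\Big)\nu_x(da),
\]
and its derivatives of the same orders are bounded by $CM_x$. The segment $u^s=\psi+sf$, $s\in[0,1]$, lies in $\U^\Lambda$, and
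\[
K=\partial_s\Sigma_t(u^s)\big|_{s=0}+\int_0^1(1-s)\,\partial_s^2\Sigma_t(u^s)\,ds .
\]

The odd part of $f$ does not contribute to the first term. Indeed, for $u=\psi$ and an odd insertion we have $F_t(-h,-\theta)=F_t(h,\theta)$, so $\Sigma_t(0,\theta)$ is even in $\theta$. Use as insertion the even part of $f_z$, evaluated at $h_z$ and divided by $CM_z$, with $0/0=0$. The $(x,y)$ entry of the first term is then at most $C\sum_z|\partial_{\theta_z}\Sigma_t(x,y)|M_z$.

For the second term, use the insertion $f_z(h_z)/(C\sqrt{M_z})$ at the potential $u^s$. The $(x,y)$ entry of the integrand is at most
\[
C\sum_{z,z'}|\partial_{\theta_z}\partial_{\theta_{z'}}\Sigma_t(x,y)|\sqrt{M_zM_{z'}}\le C\sum_z\Big(\sum_{z'}|\partial_{\theta_z}\partial_{\theta_{z'}}\Sigma_t(x,y)|\Big)M_z .
\]
In both cases \eqref{Sigma} gives the required bound on the coefficient of $M_z$.
\end{proof}

\subsection{Absorbing the nonlocal error}
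The next lemma is deterministic and does not use (H). For an operator $T$, let
\[
[T]_\gamma=\max_x\sum_y|T(x,y)|\,(1+\gamma|x-y|/R)^4 .
\]
This norm is submultiplicative. It is at most $\|T\|_\gamma$, with equality when $T$ is symmetric.

\begin{lemma}\label{lem:invert}
There are $\delta_*>0$ and $C_2$, depending only on $d$, $n$ and $\phi$, with the following property. Let $\delta\le\delta_*$, $\kappa\in(0,1]$, $0\le\gamma\le\kappa/(2C_1)$ and $M\in[0,1]^\Lambda$. Let
\[
\PP=D+E+K,\qquad\JJ=(1-\kappa)J+(1-J)Y,
\]
and assume that
\begin{itemize}
\item $D$ is block diagonal, with $|D_x|\le1-M_x$ and $|1-D_x|\le C_0M_x$;
\item $E$ is isotropic, has total mass zero, and $\|E\|_1\le\delta$;
\item $|K(x,y)|\le\sum_z\Theta(x,y,z)M_z$, with $\Theta\ge0$ and $\|\Theta\|_1\le\delta$;
\item $\|Y\|_\gamma\le\delta$.
\end{itemize}
Then $1-\JJ\PP$ is invertible and, with $\GG=(1-(1-\kappa)J(1-M))^{-1}$,
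\[
\big[\PP(1-\JJ\PP)^{-1}\big]_\gamma\le(1+C_2\delta)\,[\GG]_\gamma\le\frac{1+C_2\delta}{\kappa-C_1\gamma}.
\]
\end{lemma}

\begin{proof}
Let $q=1-\kappa$ and $X=(1-qJD)^{-1}$. The Neumann series gives $|X(x,y)|\le\GG(x,y)$. Fix a row $x_0$ and let $w(x)=(1+\gamma|x-x_0|/R)^4$. By \eqref{Jnorm}, $Jw\le(1+C_1\gamma)w$, and so
\[
\big(1-qJ(1-M)\big)w\ge(\kappa-C_1\gamma)w+qJMw .
\]
Applying the positive kernel $\GG$ and evaluating at $x_0$, we find
\begin{equation}\label{sumrule}
[\GG]_\gamma\le(\kappa-C_1\gamma)^{-1}\le2/\kappa,\qquad[\,q\GG JM\,]_\gamma\le1 .
\end{equation}
We have $X(1-J)=1-XJ(1-qD)$ and $|1-qD_x|\le\kappa+qC_0M_x$. Hence \eqref{sumrule} yields
\begin{equation}\label{lap}
[X(1-J)]_\gamma+[X(1-qJ)]_\gamma\le C .
\end{equation}
The same holds for $\GG$, which is the case $D=1-M$.

Now write
\[
1-\JJ\PP=(1-qJD)(1-Z),\qquad Z=X(1-J)Y\PP+qXJE+qXJK .
\]
Since $[\PP]_\gamma\le1+2\delta$, it suffices to prove that $[Z]_\gamma\le C\delta$. For the first term of $Z$ this follows from \eqref{lap}. With $G$ as in Lemma~\ref{lem:iso}, the second term equals $qX(1-qJ)\,GE$. It is bounded by \eqref{lap} and that lemma.

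For the third term, let $v(x)=q(\GG J)(x_0,x)\ge0$. We have to bound
\begin{equation}\label{third}
\sum_{x,y,z}v(x)\,\Theta(x,y,z)\,M_z\,w(y),
\end{equation}
and we know from \eqref{sumrule} that $\sum vw\le C/\kappa$ and $\sum vwM\le1$. Let $\rho=\diam\{x,y,z\}/R$. If $\rho>1/(2\kappa)$, then $w(y)\le w(x)(3\kappa\rho)^4$. So these triples contribute at most $C\kappa^3\delta$.

Divide the remaining triples into dyadic shells: $\rho\le1$ for $r=1$, and $r/2<\rho\le r$ for $r=2,4,\dots$, with $r\le1/\kappa$. Let $\Theta_r(x,z)$ be the sum over $y$ of the part of $\Theta$ in the shell $r$. Its row and column sums are at most $C\delta r^{-4}$. Within a shell, $w(x)$, $w(y)$ and $w(z)$ are comparable.

Let $W_r$ be the probability kernel on $\Lambda$ proportional to $e^{-|x-y|/(rR)}$, and let $\bar v=vW_r$. Then $\bar v(x)\le e\,\bar v(z)$ whenever $|x-z|\le rR$. Moreover, $v-\bar v$ is a row of $q\GG(1-qJ)\,G(1-W_r)$. So \eqref{lap} and Lemma~\ref{lem:iso} give
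\[
\sum_x|v-\bar v|(x)\,w(x)\le Cr^3 .
\]
Using $M\le1$, the contribution of the shell $r$ to \eqref{third} is therefore at most
\begin{align*}
C\sum_{x,z}\big(|v-\bar v|(x)w(x)+\bar v(z)w(z)M_z\big)\Theta_r(x,z)
&\le C\delta r^{-4}\Big(2\sum|v-\bar v|w+\sum vwM\Big)\\
&\le C\delta r^{-1}.
\end{align*}
Summing over dyadic $r$ completes the proof.
\end{proof}

\subsection{Conclusion}\label{sub:end}
Put $\delta=200\,\delta_0$, and fix $\delta_0\le1/202$ so small that $\delta\le\delta_*$ and $C_2\delta\le1/200$. Then take $R_0$ large, so that the errors $O(\ep)$ above are much smaller than $\delta$.

\begin{proposition}\label{prop:boot}
Every $\beta\in[0,\beta_L]$ satisfies {\rm(H)}, and $\tau\|A_t\|_{\gamma_t}\le1.01$ for all $t$, $u$ and $h$.
\end{proposition}

\begin{proof}
Suppose that $\beta$ satisfies (H). Apply Lemma~\ref{lem:invert} with
\[
\PP=\Pi_t(u)/\pi_t,\qquad\JJ=\pi_tJ_t,\qquad\kappa=\pi_t\tau^*_t=1-\pi_t(\beta-t),\qquad\gamma=\gamma_t .
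\]
Here $D_x=1+(u_x''(0)-1)/\pi_t$, and $M(u_x)/\pi_t$ plays the role of $M_x$. The assumptions follow from Lemma~\ref{lem:psi}, Proposition~\ref{prop:structure}, \eqref{Yt} and \eqref{pi}. The matrix $A_t=\pi_t\PP(1-\JJ\PP)^{-1}$ is symmetric, so
\[
\|A_t\|_{\gamma_t}\le\frac{1.005\,(1+C\ep)}{0.999\,\tau}\le\frac{1.01}\tau .
\]
Also $\|\Pi_t\|_{\gamma_t}\le1+C\ep$ and $\beta+\tau_0=1+O(\ep)$. So all the inequalities in (H) hold strictly.

At $\beta=0$ we have $\tau_0=1$ and $A_0=\Pi_0=\diag(u_x''(h_x))$, so (H) holds. It remains to check that the quantities in (H) are continuous in $\beta$, as long as $\frac12\le\beta+\tau_0\le2$. For fixed $\Lambda$, the $h$-derivatives of $F$ of orders $1$ to $4$ are bounded uniformly in $u$, $h$ and the covariance of $\eta$. By the heat equation, $A$ is therefore a Lipschitz function of this covariance, uniformly in $u$ and $h$. Since $\tau_0$ and $J_{s\beta}$ depend continuously on $\beta$, uniformly in $s\in[0,1]$, the claim follows.
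\end{proof}

In particular, $\beta_L$ is finite, and $\beta_L+(R/L)^2=1+O(\ep)$ by \eqref{pi}.

\begin{lemma}\label{lem:exact}
If $\beta\le\beta_L$ and $\tau\le\delta_0$, then $\|A_t\|_\op\le1/\tau_t^*$ for all $u$ and $h$.
\end{lemma}

\begin{proof}
Let $0\le\lambda<\tau_t^*$. By \eqref{Yt},
\[
J_t+\lambda=(\beta-t+\lambda)J+(1-J)(Y_t+\lambda),
\]
and $\lambda\le2\delta_0$. So Lemma~\ref{lem:invert} applies to $\PP$ as above and $\JJ=\pi_t(J_t+\lambda)$, with $\kappa=\pi_t(\tau^*_t-\lambda)$ and $\gamma=0$. It shows that
\[
1-(J_t+\lambda)\Pi_t=(1-\lambda A_t)(1+J_tA_t)^{-1}
\]
is invertible. Thus $A_t$ has no eigenvalue larger than $1/\tau_t^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
We first show that
\begin{equation}\label{deriv}
\frac d{d\beta}\,\frac1{\chi_L(\beta)}=-1+O(\ep),\qquad0\le\beta\le\beta_L .
\end{equation}
Fix $\beta$, take $u=\psi$, and let
\[
g_x(h)=\tfrac12J(x,x)\Tr\psi''(h_x)+\tfrac12\,\psi'(h_x)\cdot\sum_yJ(x,y)\psi'(h_y).
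\]
This is a constant multiple of an insertion. Let $\theta_x=\theta$ for all $x$. By the heat equation, differentiating $F_0$ in $\theta$ at $\theta=0$ is the same as differentiating it in $\beta$.

Each $g_x$ is even, so $h=0$ corresponds to $b=0$ for all small $\theta$. There $A_0$ and $\Pi_0$ are scalar convolution kernels, and their total masses $\chi(\theta)$ and $\pi(\theta)$ satisfy $\chi(\theta)^{-1}=\pi(\theta)^{-1}-\beta$, with $\beta$ fixed. The Hessian of $\sum_xg_x$ at the origin is $J+O(\ep)$, because $J(x,x)=O(\ep)$. So Lemma~\ref{lem:flow} and \eqref{Sigma} give $\pi'(0)=1+O(\ep)$. This proves \eqref{deriv}.

Integrating \eqref{deriv}, we get
\[
\chi_L(\beta)^{-1}=(R/L)^2+(1+O(\ep))(\beta_L-\beta),\qquad\beta\le\beta_L .
\]
Let $\beta_*=\liminf_{L}\beta_L=1+O(\ep)$. Then $\chi(\beta)=(1+O(\ep))/(\beta_*-\beta)$ for $\beta<\beta_*$. Hence $\beta_c=\beta_*$, and \eqref{gamma} holds.

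Now let $\beta<\beta_c$, so that $\beta\le\beta_L$ for all large $L$. The bound \eqref{DSS} is Proposition~\ref{prop:boot} at $t=0$. If $\chi_L(\beta)\ge1/\delta_0$, then Lemma~\ref{lem:exact} improves the bound to $\chi_L(\beta)$, which is an eigenvalue of the covariance at $h=0$. Finally, the left-hand side of \eqref{OZ} equals
\[
\big((\pi_0+\hat E(p))^{-1}-\beta\hat J(p)\big)^{-1}.
\]
By isotropy and \eqref{Jhat}, $|\hat E(p)|\le C\ep\min\{R^2|p|^2,1\}\le C\ep(1-\hat J(p))$. Together with \eqref{pi}, this gives \eqref{OZ}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We have just seen that $\beta\le\beta_L$ for large $L$. Take the path $J_t$ constructed above. For $\tau\le\delta_0$, (a) follows from Lemma~\ref{lem:exact} and \eqref{pi}. For $\tau>\delta_0$ it follows from Proposition~\ref{prop:boot}.

For (b), note that $|b_x-h_x|\le C$ by \eqref{b}. So $|b_x|\ge1$ outside the cube, and the numbers $M_x=M(b_x)/\pi_t$ are at least $c$ there. Lemma~\ref{lem:invert} with $\gamma=0$ gives $\|A_t\|_\op\le C[\GG]_0$. The quantity $[\GG]_0$ is at most the largest expected lifetime of a walk with step distribution $J$ which is killed with probability $c$ whenever it lands outside the cube.

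Let $k=\lceil C(1+N/R)^2\rceil$. By Lemma~\ref{lem:walk}, from any starting point the walk is in the cube after $k$ steps with probability at most $CN^d((R\sqrt k)^{-d}+L^{-d})\le\frac12$. Hence $[\GG]_0\le Ck$, which is (b).
\end{proof}

\end{document}
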